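\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[boxruled,linesnumbered]{algorithm2e}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{theorem*}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\cost}{\mathrm{cost}}

\title{One-way Communication Complexity of Maximum Matching\\ Beyond Two Parties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maximum matching in the $k$-party one-way communication model. The edges of an $n$-vertex graph are split among $k$ parties, each of whom writes once to the next, and the last must output a large matching. With messages of $\tilde O(n)$ bits, the best approximation ratio is known to be $2/3$ for two parties and to approach $1/2$ as $k$ grows. No tight bound was known for any $k\ge3$.

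We give a protocol that is optimal, up to an arbitrarily small $\eps$, for every fixed $k$. It works on general graphs and sends $O(n)$ edges. Any better ratio requires $n^{1+\Omega(1/\log\log n)}$ bits, even on bipartite graphs. The optimal ratio is the value of an extremal problem about martingales. For three parties we solve this problem exactly and obtain $(3-\sqrt3)/2\approx0.634$. For general $k$ we show that the ratio is at least $1/2+\Omega(1/k)$, where the previous guarantee was $1/2+2^{-O(k)}$.

The same analysis shows that the optimal competitive ratio of online fractional matching with $k$ batches of edges is $1/2+\Theta(1/k)$.
\end{abstract}

\section{Introduction}

This paper is about the maximum matching problem in the $k$-party one-way communication model. An adversary splits the edges of an $n$-vertex graph $G$ among parties $1,\dots,k$. The first party writes to the second, the second to the third, and so on, and party $k$ then announces a matching of $G$. We ask how large this matching can be when every message has $\tilde O(n)$ bits.

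The two ends of the range of $k$ are understood. For two parties, Goel, Kapralov and Khanna~\cite{GKK} proved that the optimal ratio on bipartite graphs is $2/3$, and Assadi and Bernstein~\cite{AB19} achieved it on general graphs. For any number of parties, passing along a greedy matching gives $1/2$. The recent construction of Assadi, Jiang and Xiang~\cite{AJX1,AJX2} shows that the optimal ratio tends to $1/2$ as $k$ grows.

Much less is known in between. The work of Behnezhad and Khanna~\cite{BK} yields a ratio of about $0.61$ for three parties. For general $k$, the protocols of Lee and Singla~\cite{LS} achieve $1/2+2^{-O(k)}$. To our knowledge, no protocol has been matched by a lower bound for any $k\ge3$.

\begin{question}
What is the best approximation ratio for matching with $k\ge3$ parties and $\tilde O(n)$ communication? Must the advantage over $1/2$ decay exponentially in $k$?
\end{question}

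We give one protocol and prove that it is optimal for every $k$. Its ratio is $1/\gamma_k$, where $\gamma_k$ is a constant, independent of $n$, introduced in Definition~\ref{def:forecast}.

\newcommand{\mainstatement}{Fix $k\ge2$ and $\eps>0$.
\begin{enumerate}
\item There is a randomized $k$-party one-way protocol for general graphs with expected approximation ratio at least $1/\gamma_k-\eps$ and messages of $O_{k,\eps}(n\log n)$ bits.
\item Every protocol with expected ratio at least $1/\gamma_k+\eps$ needs messages of $n^{1+\Omega_{k,\eps}(1/\log\log n)}$ bits, even on bipartite graphs.
\item We have $1/\gamma_3=(3-\sqrt3)/2$, and $1/\gamma_k\ge\frac12+\frac1{360k}$ for all $k\ge4$.
\end{enumerate}}

\begin{theorem}\label{thm:main}
\mainstatement
\end{theorem}

In particular, general graphs are no harder than bipartite graphs for any fixed number of parties. The protocol comes from the minimax theorem, so it is not explicit and we make no claim about its running time. For $k\ge4$ we do not have a closed form for $\gamma_k$, and we do not know whether $1/k$ is the true order of the advantage. We have not optimized the constant $360$.

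The order $1/k$ is tight in the closely related \emph{batch-arrival} model of Lee and Singla~\cite{LS}, at least for fractional matchings. There the edges arrive in $k$ batches, and the values given to the edges of a batch must be fixed before the next batch is seen.

\begin{theorem}\label{thm:batch}
For $k\ge4$, the optimal competitive ratio of online fractional matching with $k$ batches lies between $\frac12+\frac1{360k}$ and $\frac12+\frac1{2k}$.
\end{theorem}

The algorithm is new, and the impossibility bound uses an instance of Gamlath et al.~\cite{GKMSW}. Lee and Singla's guarantee of $1/2+2^{-O(k)}$ holds for integral matchings as well, and Theorem~\ref{thm:batch} does not improve it in that setting.

\paragraph*{Relation to streaming algorithms.}
A single-pass streaming algorithm gives a one-way protocol for any number of parties, and this is how streaming lower bounds for matching are proved. Theorem~\ref{thm:main} measures the reach of that method. Three parties can rule out every ratio above $(3-\sqrt3)/2$ and none below it. Ruling out a ratio of $1/2+\eps$ takes $\Omega(1/\eps)$ parties, whereas earlier protocols only showed that $\Omega(\log(1/\eps))$ are needed.

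\subsection{Our Techniques}

Our starting point is the method that Derakhshan, Ghasemi and Rajaraman~\cite{DGR} developed for minimum vertex cover. They use the minimax theorem to give a party a distribution over the inputs she cannot see. She computes the probability $c_v$ that each vertex lies in an optimal cover, and commits to a cover of her own edges that is cheap under weights derived from these marginals. An induction over the parties gives the ratio $2-2^{1-k}+\eps$, so the advantage is halved by each additional party.

We keep the minimax step and the marginals, and use marginals in two ways. In the \emph{protocol}, a party computes the probability that the optimal matching covers each vertex by one of her edges. She sends a sparse fractional matching with these probabilities as its vertex loads. In the \emph{analysis}, we follow the probability $c_v$ that $v$ lies in a minimum vertex cover of the graph that the last party ends up holding. As messages accumulate, $c_v$ evolves as a martingale. A maximal inequality for this martingale replaces the induction, and this removes the exponential loss.

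The analysis uses only two properties of the protocol. We call any structure with these properties a \emph{forecast}, and $\gamma_k$ is the worst ratio that a forecast can have. Conversely, every forecast can be turned into a hard input distribution. This is why the protocol is optimal even for those $k$ for which we cannot evaluate $\gamma_k$.

Section~\ref{sec:overview} explains the argument on bipartite graphs. Section~\ref{sec:protocol} gives the protocol for general graphs and the upper bounds on $\gamma_k$. Section~\ref{sec:lower} contains the lower bound, Section~\ref{sec:batch} treats batch arrivals, and Section~\ref{sec:main} assembles the proof of Theorem~\ref{thm:main}.

\subsection{Related Work}

Before~\cite{DGR}, Assadi and Behnezhad~\cite{AB21} used the minimax theorem and distribution-dependent sparsifiers for two-party matching under a random partition of the edges. Our separate treatment of edges with large and small marginals is a standard device from stochastic matching; see, for example,~\cite{AKL}.

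Closest to our lower bound is the \emph{blueprint} framework of Assadi, Jiang and Xiang~\cite{AJX1,AJX2}, which converts a constant-size combinatorial object into a streaming lower bound. A forecast is essentially a fractional blueprint. Lemma~\ref{lem:lower} is a version of their conversion, and it uses the nearly orthogonal directions of~\cite{FLN,GKK,Kap}. We prove it in full because we need to count the parties and to allow fractional covers. Our contribution is the converse, that no protocol is forced to do worse than the worst forecast, together with the bounds on $\gamma_k$.

\subsection{Preliminaries}

The input is a tuple $(E_1,\dots,E_k)$ of edge sets on a known vertex set $V$ of size $n$, and $G=(V,\bigcup_tE_t)$. The protocol allows the sets to overlap, and the lower bound uses disjoint sets. Party $t<k$ sees $E_t$ and the message $M_{t-1}$, and sends $M_t$. Parties have private coins and unlimited computational power. The output must always be a matching of $G$. A protocol has \emph{ratio} $\rho$ if, on every input, the expected size of its output is at least $\rho\,\mu(G)$, where $\mu(G)$ is the size of a maximum matching.

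\medskip\noindent\textbf{Notation.} For a nonnegative vector $x$, let $|x|$ be the sum of its entries. If $x$ is indexed by pairs of vertices, $x(v)=\sum_ux_{uv}$ is the \emph{load} of $v$. For each input we fix a maximum matching $O$ of $G$, and we let $O_t$ consist of the edges of $O$ whose first holder is party $t$. We use the Tutte--Berge formula~\cite{Sch} in the following form: every graph $H$ has a vertex set $U$ such that $\mu(H)=|U|+\sum_K\lfloor|K|/2\rfloor$, where $K$ ranges over the components of $H-U$.

\section{An Overview of the Protocol on Bipartite Graphs}\label{sec:overview}

Suppose for this section that $G$ is bipartite and that the input is drawn from a distribution known to everyone. Party $t<k$ computes, for each vertex $v$, the probability that $O_t$ matches $v$ given what she has seen. These numbers are the loads of a fractional matching of $E_t$. There are only $n$ of them, so they are also the loads of a fractional matching supported on at most $n$ edges. She appends these edges to the message. The last party outputs a maximum matching of the graph $H$ formed by the edges she receives and her own.

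Let $C$ be a minimum vertex cover of $H$. By K\H{o}nig's theorem, $|C|$ is the size of the output. Put $c_t(v)=\Pr[v\in C\mid M_t]$ for $t<k$, and let $c_k(v)$ be the indicator of $v\in C$. Each message contains the previous one, so $c_1(v),\dots,c_k(v)$ is a martingale. If party $t$ sends the edge $uv$, then $C$ is certain to cover it, and hence $c_t(u)+c_t(v)\ge1$.

\medskip\noindent\textbf{Prices.}
Take nondecreasing functions $\phi_t:[0,1]\to[0,1]$ with $\phi_t(c)+\phi_t(1-c)=1$, and give $v$ the price $\phi_t(c_t(v))$ at stage $t$. These prices cover the edges sent by party $t$. Her loads are the probabilities of being matched by $O_t$, and $O$ matches each vertex at most once. It follows that
\[
\E|O|\le\sum_v\E\Big[\max_t\phi_t(c_t(v))\Big].
\]
For two parties, let $\phi_1(c)$ be $2c-\frac12$ clipped to $[0,1]$, and let $\phi_2(c)=c$. A vertex with $c_1(v)=c$ pays $c+(1-c)\phi_1(c)\le\frac32c$ in expectation. This recovers the ratio $2/3$. For any $k$, a step function at $1/2$ together with Doob's maximal inequality recovers the ratio $1/2$.

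To gain $\Omega(1/k)$, we replace the step by a ramp that widens over time. A martingale that climbs the ramp in a few steps overshoots, and one that climbs slowly finds that the top has moved away. To get the exact value for three parties, we use the further fact that an edge sent at stage $1$ also constrains $c_2$. The first price then depends on the whole conditional law of $c_2(v)$.

\section{The $k$-Party Protocol}\label{sec:protocol}

\subsection{A Two-Player Game}

We first justify the assumption that the input distribution is known.

\begin{lemma}\label{lem:minimax}
Fix $n$, $k$, $B$ and $\rho$. Suppose that for every input distribution $\nu$ with rational probabilities, some deterministic protocol with messages of at most $B$ bits satisfies $\E_\nu|\mathrm{output}|\ge\rho\,\E_\nu\mu(G)$. Then for every $\eps>0$ there is a randomized protocol with ratio $\rho-\eps$ and messages of $B+O(\log(kn/\eps))$ bits.
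\end{lemma}

\begin{proof}
One player chooses a deterministic protocol with $B$-bit messages, and the other chooses an input with $\mu(G)\ge1$. The payoff is $|\mathrm{output}|/\mu(G)$. This is a finite game with rational payoffs, so the second player has a rational optimal strategy $\pi$. Let $\nu$ give each input a probability proportional to its probability under $\pi$ divided by $\mu(G)$. Every protocol satisfies
\[
\E_\pi\left[\frac{|\mathrm{output}|}{\mu(G)}\right]=\frac{\E_\nu|\mathrm{output}|}{\E_\nu\mu(G)},
\]
so the value of the game is at least $\rho$. By the minimax theorem, some distribution over deterministic protocols has ratio $\rho$.

We remove the shared randomness as in Newman's theorem~\cite{New}. There are at most $2^{kn^2}$ inputs. By Hoeffding's inequality and a union bound, some list of $O(kn^2/\eps^2)$ protocols drawn from this distribution has average payoff at least $\rho-\eps$ on every input. The first party chooses an index into the list, and it is forwarded with each message.
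\end{proof}

The next definition records what the argument of Section~\ref{sec:overview} needs. In that argument, $T_v$ is the party whose edge of $O$ matches $v$, and $y$ is the indicator vector of $C$.

\begin{definition}[Forecast]\label{def:forecast}
A \emph{$k$-stage forecast} consists of a finite set $W$, a finite probability space with a filtration $\F_1\subseteq\dots\subseteq\F_k$ in which $\F_k$ contains all events, and
\begin{itemize}
\item a random vector $y\in[0,1]^W$,
\item a random time $T_v\in\{1,\dots,k,\infty\}$ for each $v\in W$,
\item for each $t$, an $\F_t$-measurable vector $x^t\ge0$ indexed by unordered pairs of distinct elements of $W$.
\end{itemize}
All probabilities and values are rational, and for all $t,u,v$ we require
\begin{align}
&x^t(v)\le\Pr[T_v=t\mid\F_t],\tag{F1}\label{F1}\\
&x^t_{uv}>0\ \Longrightarrow\ y_u+y_v\ge1.\tag{F2}\label{F2}
\end{align}
The \emph{mass} of the forecast is $\E\sum_t|x^t|$ and its \emph{cost} is $\E|y|$. We let $\gamma_k$ be the supremum of $\mass/\cost$ over all $k$-stage forecasts of positive cost.
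\end{definition}

A forecast of cost zero has mass zero, so $\mass\le\gamma_k\cdot\cost$ always holds. A single edge shows that $\gamma_k\ge1$. Adding empty stages shows that $\gamma_k$ is nondecreasing in $k$, and Lemma~\ref{lem:gammak} below shows that it is less than $2$.

\subsection{The Protocol}

Fix a rational distribution $\nu$ and a rational $\eps\in(0,\frac1{8k}]$, and put $\xi=\eps^5$. Algorithm~\ref{alg} differs from the bipartite protocol in that it keeps the sparse fractional matching well spread. This limits the damage that odd cycles can do. If a party sees something that has probability zero under $\nu$, she adds no edges.

\begin{algorithm}[ht]
\caption{Party $t$, given the distribution $\nu$}\label{alg}
\eIf{$t<k$}{
For each $e\in E_t$, let $p_e=\Pr_\nu[e\in O_t\mid M_{t-1},E_t]$.\\
Call $e$ \emph{heavy} if $p_e>\xi$, and \emph{light} otherwise.\\
Let $\tilde x^t$ be an extreme point of the set of vectors on the light edges that have entries in $[0,\xi]$ and the same loads as the restriction of $p$ to the light edges.\\
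Form $M_t$ by appending to $M_{t-1}$ two lists: the heavy edges, and the support of $\tilde x^t$.
}{
Output a maximum matching of the graph $H$ formed by $E_k$ and the edges in $M_{k-1}$.
}
\end{algorithm}

\begin{lemma}\label{lem:comm}
Each party appends at most $n+n/(2\xi)$ edges.
\end{lemma}

\begin{proof}
The extreme point is defined by $n$ equations and by bounds on the coordinates, so at most $n$ of its coordinates lie strictly between $0$ and $\xi$. Every other appended edge is heavy or has $\tilde x^t_e=\xi$. The heavy part of $p$ and the vector $\tilde x^t$ have total value $|p|\le n/2$, so there are at most $n/(2\xi)$ such edges.
\end{proof}

\begin{lemma}\label{lem:approx}
Algorithm~\ref{alg} satisfies $\E_\nu\mu(G)\le(1+O(k\eps))\,\gamma_k\,\E_\nu\mu(H)$.
\end{lemma}

\begin{proof}
We build a forecast whose mass is nearly $\E\mu(G)$ and whose cost is nearly $\E\mu(H)$.

For $t<k$, let $L_t$ consist of the edges of $O_t$ that are light for party $t$. Let $O^*=O\setminus\bigcup_{t<k}L_t$. Every edge of $O^*$ is heavy or belongs to $E_k$, so $O^*\subseteq H$. Put $\bar x^t=\E[\tilde x^t\mid M_t]$. This vector has entries at most $\xi$ and is supported on edges of $H$. Since $M_t$ is a function of $(M_{t-1},E_t)$, the tower property gives
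\begin{equation}\label{eq:loads}
\bar x^t(v)=\Pr[L_t\text{ matches }v\mid M_t],\qquad \E|\bar x^t|=\E|L_t|.
\end{equation}

\smallskip\noindent\textbf{An almost feasible cover.}
Take a Tutte--Berge set $U$ for $H$. Call a component $K$ of $H-U$ \emph{small} if $|K|\le1/\eps$, and let $\sigma$ be the sum of $\lfloor|K|/2\rfloor$ over the small components. Define $y^0$ to be $1$ on $U$, $0$ on the small components, and $1/2$ on the other components. Then $y^0$ covers every edge of $H$ that does not lie inside a small component. A component that is not small has $\lfloor|K|/2\rfloor\ge(1-\eps)|K|/2$, so
\[
|y^0|\le\frac{\mu(H)-\sigma}{1-\eps}.
\]
The small components contain at most $\sigma$ edges of the matching $O^*$. Let $O^{**}$ consist of the other edges of $O^*$. Since $\binom{|K|}2\le|K|\lfloor|K|/2\rfloor$, at most $\mu(H)/\eps$ pairs of vertices lie inside small components.

\smallskip\noindent\textbf{Thinning.}
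Let $\zeta=\eps^3$. For each $t<k$, use fresh coins to keep each pair $e$ independently with probability $\bar x^t_e/\zeta\le\eps^2$, and give every kept pair weight $\zeta$. Call $v$ \emph{overloaded} if its load now exceeds $\bar x^t(v)+\eps$. Delete all kept pairs that have an overloaded endpoint, and call the result $\hat x^t$.

Condition on $M_t$ and on a pair $uv$ being kept. The load of $v$ from the other pairs has mean at most $\bar x^t(v)$ and variance at most $\zeta$. By Chebyshev's inequality, $v$ is overloaded with probability at most $\zeta/(\eps-\zeta)^2\le2\eps$, and the same holds for $u$. Hence
\begin{equation}\label{eq:thin}
\hat x^t(v)\le\bar x^t(v)+\eps,\qquad \E|\hat x^t|\ge(1-4\eps)\,\E|L_t|.
\end{equation}
Obtain $y$ from $y^0$ by raising to $1$ one endpoint of each kept pair that lies inside a small component. Then $y$ covers $O^{**}$ and the support of every $\hat x^t$. Given the input, the expected number of raised vertices is at most $k\eps^2\cdot\mu(H)/\eps$. Therefore
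\begin{equation}\label{eq:cost}
\E|y|\le\frac{\E[\mu(H)-\sigma]}{1-\eps}+k\eps\,\E\mu(H).
\end{equation}

\smallskip\noindent\textbf{The forecast.}
Let $J$ be an independent random variable that equals each of $1,\dots,k-1$ with probability $\eps$, and equals $0$ with the remaining probability $\kappa=1-(k-1)\eps$. If $J\ge1$, set $T_v=J$ for all $v$. If $J=0$, set $T_v=t$ when $L_t$ matches $v$, set $T_v=k$ when $O^{**}$ matches $v$, and set $T_v=\infty$ otherwise. For $t<k$, let $\F_t$ be generated by $M_t$ and the thinning outcomes of stages $1,\dots,t$, and put $x^t=\kappa\hat x^t$. Let $\F_k$ contain all events, and let $x^k$ be the indicator vector of $O^{**}$ if $J=0$ and zero otherwise.

Condition \eqref{F2} was checked above, and \eqref{F1} is immediate for $t=k$. For $t<k$, the thinning outcomes up to stage $t$ are independent of the input given $M_t$, because $M_t$ determines all earlier messages. So \eqref{eq:loads} and \eqref{eq:thin} give
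\[
\Pr[T_v=t\mid\F_t]=\kappa\bar x^t(v)+\eps\ge\kappa\hat x^t(v)=x^t(v).
\]
Thus we have a forecast. Its mass is at least $\kappa(1-4\eps)\,\E[|O|-\sigma]$, and so
\[
\E|O|\le\frac{\gamma_k\,\E|y|}{\kappa(1-4\eps)}+\E\sigma .
\]
Substitute \eqref{eq:cost}. Since $\gamma_k\ge1$, the total coefficient of $\E\sigma$ is nonpositive, and the lemma follows.
\end{proof}

\subsection{Technical Lemmas}

Both of our upper bounds on $\gamma_k$ use the following form of weak duality.

\begin{lemma}\label{lem:prices}
In a forecast, let $P_t(v)\ge0$ be $\F_t$-measurable prices such that $P_t(u)+P_t(v)\ge1$ whenever $x^t_{uv}>0$. Then $\mass\le\sum_v\E\max_tP_t(v)$.
\end{lemma}

\begin{proof}
We have $|x^t|\le\sum_vP_t(v)x^t(v)$. By \eqref{F1}, the expectation of the right side is at most $\sum_v\E[P_t(v)\mathbf 1_{T_v=t}]$. Now sum over $t$.
\end{proof}

We begin with the widening ramps.

\begin{lemma}\label{lem:ramp}
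Let $k\ge4$, $w=1/(30\sqrt k)$ and $u_t=w(1+t/k)$. Let $\phi_t(c)$ be $\frac12+(c-\frac12)/u_t$ clipped to $[0,1]$. Then $\phi_t(c)+\phi_t(c')\ge1$ whenever $c+c'\ge1$, and every nonnegative martingale $c_1,\dots,c_k$ satisfies
\[
\E\max_t\phi_t(c_t)\le\Big(2-\frac1{90k}\Big)\E c_k .
\]
\end{lemma}

\begin{proof}
The first claim holds because $\phi_t$ is nondecreasing and $\phi_t(c)+\phi_t(1-c)=1$.

Put $r_0=-1$, $r_t=2\max_{s\le t}\phi_s(c_s)-1$ and $d_t=r_t-r_{t-1}$. If $d_t>0$, then $\phi_t(c_t)=(1+r_t)/2>0$, and so $c_t\ge(1+u_tr_t)/2$. In every case, then, $d_t/2\le c_td_t/(1+u_tr_t)$. The coefficient of $c_t$ is known at time $t$, so we may replace $c_t$ by $c_k$ inside the expectation:
\[
\E\max_t\phi_t(c_t)=\E\sum_t\frac{d_t}2\le\E[c_kR],\qquad\text{where } R=\sum_{t=1}^k\frac{d_t}{1+u_tr_t}.
\]
It remains to show that $R\le2-1/(90k)$ for all $-1=r_0\le r_1\le\dots\le r_k\le1$. The last term of $R$ increases with $r_k$, so we may assume $r_k=1$, and then $\sum_td_t=2$. For $|z|\le2w\le1/30$ we have $1/(1+z)\le1-z+5w^2$. Hence
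\[
R\le2-\sum_tu_td_tr_t+10w^2 .
\]
Write $e_t=1-r_t^2$, so that $e_0=e_k=0$ and $2d_tr_t=d_t^2+e_{t-1}-e_t$. Summation by parts gives
\[
\sum_tu_td_tr_t=\frac12\sum_tu_td_t^2+\frac w{2k}\sum_te_t\ge\frac w2S,
\qquad\text{where } S=\sum_t\Big(d_t^2+\frac{e_t}k\Big).
\]
For $r\in[r_{t-1},r_t]$ we have $1-r^2\le e_t+2(r_t-r)$. Also $d_te_t\le\frac{\sqrt k}2(d_t^2+e_t/k)$, because $0\le e_t\le1$. Therefore
\[
\frac43=\int_{-1}^1(1-r^2)\,dr\le\sum_t(d_te_t+d_t^2)\le\Big(\frac{\sqrt k}2+1\Big)S\le\sqrt k\,S .
\]
We conclude that $R\le2-\frac{2w}{3\sqrt k}+10w^2=2-\frac1{90k}$.
\end{proof}

\begin{lemma}\label{lem:gammak}
For $k\ge4$ we have $\gamma_k\le2-1/(90k)$.
\end{lemma}

\begin{proof}
Let $c_t(v)=\E[y_v\mid\F_t]$. The event $x^t_{uv}>0$ belongs to $\F_t$, so by \eqref{F2} it implies $c_t(u)+c_t(v)\ge1$. Apply Lemma~\ref{lem:prices} with $P_t(v)=\phi_t(c_t(v))$, and then Lemma~\ref{lem:ramp} to each vertex.
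\end{proof}

For three stages we need a specific function. Define $\Phi:(0,\infty)\to(0,1)$ by
\[
\Phi(s)=\begin{cases}
s,&s\le1/3,\\[2pt]
\frac12+\frac s4-\frac1{12s},&1/3\le s\le1,\\[2pt]
1-\frac1{3s},&s\ge1.
\end{cases}
\]
It is an increasing bijection, and $\Phi(s)+\Phi(1/(3s))=1$.

\begin{lemma}\label{lem:Phi}
For all $s,q>0$ we have $\Phi(s)\le s$ and $\Phi(s)\le s+q-3sq(1-\Phi(q))$.
\end{lemma}

\begin{proof}
Let $h(a)=3a(1-\Phi(a))$. This equals $3a(1-a)$ for $a\le1/3$, equals $1-\frac34(1-a)^2$ for $1/3\le a\le1$, and equals $1$ for $a\ge1$. Since $\Phi(s)/s=h(1/(3s))$ and $h\le1$, the first claim follows. After division by $s$, the second claim says that
\[
\Delta(a,b):=h(a)+h(b)-1-3ab\le0
\]
for $a=q$ and $b=1/(3s)$. We check this for all $0<a\le b$, which suffices by symmetry. Note that $\Delta(\frac13,\frac13)=0$.
\begin{itemize}
\item If $b\ge1$, then $\Delta=h(a)-3ab\le3a-3ab\le0$.
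\item If $a\le1/3\le b\le1$, then $\Delta=-3\big(a-\frac{1-b}2\big)^2\le0$.
\item On $(0,\frac13]^2$ we have $\partial_a\Delta=3-6a-3b\ge0$, and likewise for $b$. So $\Delta\le\Delta(\frac13,\frac13)$.
\item On $[\frac13,1]^2$ we have $\partial_a\Delta=\frac32(1-a)-3b\le0$, and likewise for $b$. So $\Delta\le\Delta(\frac13,\frac13)$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:gamma3}
We have $\gamma_3\le1+1/\sqrt3$.
\end{lemma}

\begin{proof}
Let $g=1/\sqrt3$ and $\phi(c)=\Phi(gc/(1-c))$, extended continuously by $\phi(0)=0$ and $\phi(1)=1$. Then $\phi$ is increasing, and $\phi(c)+\phi(1-c)=1$ because $g^2=1/3$. Define
\[
\alpha(c)=(1-c)\phi(c)-gc,\qquad\beta_p(c)=(1-c)p-gc .
\]
Lemma~\ref{lem:Phi} gives $\alpha\le0$, and each $\beta_p$ is decreasing in $c$.

\smallskip\noindent\textbf{The prices.}
In a three-stage forecast, let $c_v=\E[y_v\mid\F_2]$ and
\[
A_v(p)=\E\big[\max\{\alpha(c_v),\beta_p(c_v)\}\mid\F_1\big].
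\]
The function $A_v$ is continuous and nondecreasing, and $A_v(0)\le0$. Let $P_1(v)$ be the largest $p\in[0,1]$ with $A_v(p)\le0$. Put $P_2(v)=\phi(c_v)$ and $P_3(v)=y_v$. Then
\[
\max_tP_t(v)\le y_v+(1-y_v)\max\{P_1(v),P_2(v)\}.
\]
Given $\F_2$, the right side has expectation $(1+g)c_v+\max\{\alpha(c_v),\beta_{P_1(v)}(c_v)\}$. By the choice of $P_1(v)$, it follows that $\E\max_tP_t(v)\le(1+g)\,\E y_v$. The prices $P_2$ and $P_3$ satisfy the hypothesis of Lemma~\ref{lem:prices} by \eqref{F2}. It remains to verify that hypothesis for $P_1$.

\smallskip\noindent\textbf{A pointwise inequality.}
Fix $p\in(0,1)$, and put $q=\Phi^{-1}(p)$ and $\lambda=g/q$. Replacing $p$ by $1-p$ replaces $q$ by $1/(3q)$ and $\lambda$ by $1/\lambda$. We claim that for all $c,c'\in[0,1]$ with $c+c'\ge1$,
\begin{equation}\label{eq:pair}
\lambda\max\{\alpha(c),\beta_p(c)\}+\max\{\alpha(c'),\beta_{1-p}(c')\}\le0 .
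\end{equation}
There are four sums to check. The sum $\lambda\alpha(c)+\alpha(c')$ is nonpositive because $\alpha\le0$.

Next, apply the second inequality of Lemma~\ref{lem:Phi} with $s=gc/(1-c)$ and multiply by $1-c$. This gives
\[
\alpha(c)\le q(1-c)-3gq(1-p)c=-\beta_{1-p}(1-c)/\lambda,
\]
which extends to $c\in\{0,1\}$ by continuity. Since $c'\ge1-c$, we obtain $\lambda\alpha(c)+\beta_{1-p}(c')\le0$. The same argument with $(c,p,\lambda)$ and $(c',1-p,1/\lambda)$ exchanged gives $\lambda\beta_p(c)+\alpha(c')\le0$.

Finally,
\[
\lambda\beta_p(c)+\beta_{1-p}(c')\le\lambda\beta_p(c)+\beta_{1-p}(1-c)=(1-c)(\lambda p-g)+c(1-p-\lambda g).
\]
Both coefficients are nonpositive, because $p=\Phi(q)\le q$ and $1-p=\Phi(1/(3q))\le1/(3q)=\lambda g$. This proves \eqref{eq:pair}.

\smallskip\noindent\textbf{The first prices cover the first stage.}
Consider an atom of $\F_1$ on which $x^1_{uv}>0$. By \eqref{F2}, $c_u+c_v\ge1$ throughout this atom. If $P_1(u)+P_1(v)<1$, choose $p$ with $P_1(u)<p<1-P_1(v)$. Then $A_u(p)>0$ and $A_v(1-p)>0$. But the conditional expectation of \eqref{eq:pair} says that $\lambda A_u(p)+A_v(1-p)\le0$, a contradiction.
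\end{proof}

\section{A Lower Bound for Every Number of Parties}\label{sec:lower}

We now turn a forecast into a hard distribution. The graph contains copies of all outcomes of the forecast side by side, and hidden directions determine which vertex follows which outcome. Almost every edge joins two vertices that follow the same outcome, so it is covered by $y$. The few exceptions complete a large matching, but their holder cannot tell which they are.

\begin{lemma}\label{lem:lower}
For every $k\ge2$ and $\eps>0$ there is $c>0$ such that, for all large $n$, every $k$-party protocol with messages of at most $n^{1+c/\log\log n}$ bits has ratio less than $1/\gamma_k+\eps$ on bipartite graphs.
\end{lemma}

\begin{proof}
Fix a forecast with $\cost/\mass<1/\gamma_k+\eps/2$. We may assume that its probability space is uniform on $\Z_m^k$ and that $\F_t$ is generated by the first $t$ letters. To arrange this, let $m$ be a common denominator of the transition probabilities between atoms of consecutive $\sigma$-fields, and let the $t$-th letter select the atom of $\F_t$. For a prefix $h\in\Z_m^t$, write $x^t(h)$ for the value of $x^t$ on $h$. Choose an integer $N$ that clears the denominators of all these values.

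\smallskip\noindent\textbf{A template matching.}
A \emph{slot} is a triple $(v,\omega,i)\in W\times\Z_m^k\times[N]$, and we take a left and a right copy of every slot. For each $v$, $t$ and $h\in\Z_m^t$, form the pool of slots $(v,\omega,i)$ for which $\omega$ extends $h$ and $T_v(\omega)=t$. The pools are disjoint. By \eqref{F1}, each has at least $Nm^{k-t}\sum_ux^t_{uv}(h)$ slots.

So, for every $t$, $h$ and ordered pair $(u,v)$, we can match $Nm^{k-t}x^t_{uv}(h)$ left slots from the pool of $(u,t,h)$ to right slots from the pool of $(v,t,h)$, without using any slot twice on the same side. Call these the \emph{template edges of stage $t$}. Altogether they form a matching of size $2Nm^k\cdot\mass$.

\smallskip\noindent\textbf{Hidden directions.}
Let $\delta,\eta>0$ be small constants and let $d$ be large. By Hoeffding's inequality and a union bound, there is a set $D\subseteq\{\pm1\}^d$ of size $\lfloor e^{\delta^2d/4}\rfloor$ whose distinct members satisfy $|\langle s,s'\rangle|\le\delta d$. Let $X=\Z_{md}^d$. For $s\in D$ and $z\in X$ define
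\[
\chi_s(z)=\big\lfloor(\langle z,s\rangle\bmod md)/d\big\rfloor\in\Z_m .
\]
The function $\chi_s$ takes each value equally often, and $\chi_s(z+js)=\chi_s(z)+j$. Call $z$ \emph{safe} for $s$ if $\langle z,s\rangle\bmod d$ lies in $[m\delta d,\,d-m\delta d)$. At most a $3m\delta$ fraction of $X$ is unsafe. If $z$ is safe for $s$, then
\begin{equation}\label{eq:safe}
\chi_s(z+js')=\chi_s(z)\qquad\text{for all }s'\in D\setminus\{s\}\text{ and }|j|<m .
\end{equation}
Draw $s_1,\dots,s_k$ independently and uniformly from $D$. For $z=(z_1,\dots,z_k)\in X^k$, let $\omega(z)=(\chi_{s_1}(z_1),\dots,\chi_{s_k}(z_k))$. Call $z$ safe if every $z_r$ is safe for $s_r$.

\smallskip\noindent\textbf{The input.}
Each side of the graph has vertex set $W\times X^k\times[N]$. Put $Q=2N|X|^k$, so that there are $Q|W|$ vertices. Take any template edge of stage $t$, from $(u,\omega,i)$ to $(v,\omega',i')$. Take any $z$ such that $\omega(z)$ agrees with $\omega$ in the first $t$ letters, and any \emph{guess} $(s'_{t+1},\dots,s'_k)\in D^{k-t}$. These define a \emph{candidate} edge of party $t$, from the left vertex $(u,z,i)$ to the right vertex $(v,z',i')$, where
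\[
z'_r=z_r\quad(r\le t),\qquad z'_r=z_r+(\omega'_r-\omega_r)s'_r\quad(r>t),
\]
and letters are read as integers in $\{0,\dots,m-1\}$. An edge that is a candidate of several parties is assigned only to the first. The candidates assigned to party $t$ depend only on $s_1,\dots,s_t$. She receives each of them independently with probability $1-\eta$.

\smallskip\noindent\textbf{A large matching.}
For each template edge, use the correct guess and all $z$ with $\omega(z)=\omega$. Then $\omega(z')=\omega'$, and the map $z\mapsto z'$ is injective. Distinct template edges use distinct slots, so all these candidates together form a matching. Its size is $(|X|/m)^k\cdot2Nm^k\cdot\mass$, and therefore
\begin{equation}\label{eq:big}
\E\mu(G)\ge(1-\eta)\,Q\cdot\mass .
\end{equation}

\smallskip\noindent\textbf{A small cover of almost all candidates.}
On both sides, give the vertex $(v,z,i)$ the value $y_v(\omega(z))$ if $z$ is safe, and the value $1$ otherwise. These values sum to at most $Q(\cost+3km\delta|W|)$. Call a candidate \emph{exposed} if the values of its endpoints sum to less than $1$.

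Fix, for each candidate of party $t$, one way of generating it, and suppose that its guess has $s'_r\ne s_r$ for all $r>t$. If $z$ is unsafe, the candidate is not exposed. If $z$ is safe, then $\omega(z')=\omega(z)$ by \eqref{eq:safe}. Moreover $x^t_{uv}>0$ at the outcome $\omega(z)$, since that outcome shares its first $t$ letters with $\omega$. By \eqref{F2}, the candidate is again not exposed. Thus no candidate of party $k$ is exposed. Given $s_1,\dots,s_t$, each candidate of party $t<k$ is exposed with probability at most $k/|D|$.

\smallskip\noindent\textbf{Few exposed edges are output.}
Consider a protocol with messages of at most $B$ bits. Fix its coins, an index $t<k$, the directions $s_1,\dots,s_t$, and the inputs of the earlier parties. For each possible message $M$ of party $t$, let $K(M)$ consist of the candidates that are present in every input on which she sends $M$.

Any of her candidates that appears in the output lies in $K(M_t)$. Otherwise, changing only her input would leave the output unchanged and make it invalid. There are fewer than $2^{B+1}$ messages, and $M$ is sent with probability at most $(1-\eta)^{|K(M)|}$. Hence $\Pr[|K(M_t)|\ge j]\le2^{B+1}(1-\eta)^j$, which gives $\E|K(M_t)|\le(B+3)/\eta$.

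The set $K(M_t)$ is independent of $s_{t+1},\dots,s_k$. Summing over $t$, the expected number of exposed edges in the output is at most $k^2(B+3)/(\eta|D|)$. The other edges of the output form a matching that is covered by the vertex values. So
\begin{equation}\label{eq:small}
\E|\mathrm{output}|\le Q\big(\cost+3km\delta|W|\big)+\frac{k^2(B+3)}{\eta|D|}.
\end{equation}

If $B\le Q\sqrt{|D|}$, the last term is $o(Q)$ as $d\to\infty$. For small enough $\delta$ and $\eta$, the bounds \eqref{eq:big} and \eqref{eq:small} then show that the ratio is less than $1/\gamma_k+\eps$.

Given $n$, choose the largest $d$ with $Q|W|\le n$ and pad with isolated vertices. Then $d=\Theta(\log n/\log\log n)$ and $n=O(d^kQ)$, while $|D|=2^{\Omega(d)}$. So $n^{1+c/\log\log n}\le Q\sqrt{|D|}$ for a small enough constant $c>0$.
\end{proof}

The following forecast shows that Lemma~\ref{lem:gamma3} is tight.

\begin{lemma}\label{lem:example}
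We have $\gamma_3\ge1+1/\sqrt3$.
\end{lemma}

\begin{proof}
Let $a,b$ be positive integers and $c=a/(a+b)$. Take two sets $L$ and $R$ of size $a$, a set $F$ of size $b$, and a private partner $v^*$ for each vertex $v$ of these three sets.

Nothing is known at stage $1$. At stage $2$, a fair coin declares one of $L,R$ \emph{high} and the other \emph{low}. At stage $3$, an independent coin chooses the cover. With probability $c$ it is the high set, and otherwise it is the union of the low set and $F$. Let $y$ be the indicator vector of the cover. Then $\cost=a+b(1-c)$.

Set $T_v=T_{v^*}=3$ for each $v$ in the cover. For $v$ outside the cover, set $T_{v^*}=\infty$, and set $T_v=1$ if $v$ is low and $T_v=2$ if $v$ is high or in $F$. Define the three stages as follows.
\begin{itemize}
\item Stage $1$ puts $c/(2a)$ on every pair in $L\times R$. Each load is $c/2=\Pr[T_v=1]$.
\item Stage $2$ puts $1/(a+b)$ on every pair between the high set and $F$. A high vertex has load $1-c$ and a vertex of $F$ has load $c$. In both cases this equals $\Pr[T_v=2\mid\F_2]$.
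\item Stage $3$ puts $1$ on $vv^*$ for each $v$ in the cover.
\end{itemize}
Every pair with a positive value meets the cover, so this is a forecast. Its mass is $ac/2+ab/(a+b)+\cost$, and hence
\[
\frac{\mass}{\cost}=1+\frac{a^2/2+ab}{a^2+ab+b^2}.
\]
As $b/a\to(\sqrt3-1)/2$, this tends to $1+1/\sqrt3$.
\end{proof}

\section{Online Matching with Batch Arrivals}\label{sec:batch}

In this model the algorithm knows $V$ and $k$ and remembers everything it has seen. On receiving $E_t$, it irrevocably assigns nonnegative values to the edges of $E_t$, keeping the total load of every vertex at most $1$. Its total value is compared with $\mu(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Fix a distribution $\nu$ over inputs, and let $\F_t$ be generated by $E_1,\dots,E_t$. The best online algorithm for $\nu$ solves a finite linear program. It maximizes $\E\sum_t|x^t|$ over $\F_t$-measurable vectors $x^t\ge0$ supported on $E_t$, subject to $\sum_tx^t(v)\le1$ for every vertex and every input. By duality, the optimal value equals $\E|y|$ for some random vector $y\ge0$ satisfying
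\[
\E[y_u+y_v\mid\F_t]\ge1\qquad\text{for all }t\text{ and all }uv\in E_t .
\]
Put $c_t(v)=\E[y_v\mid\F_t]$. By Lemma~\ref{lem:ramp}, the values $\max_t\phi_t(c_t(v))$ form a fractional vertex cover of $G$ whose expected size is at most $(2-\frac1{90k})\E|y|$. So some online algorithm has expected value at least $(\frac12+\frac1{360k})\E_\nu\mu(G)$.

Online algorithms form a polytope, on which the value for each input is linear. The minimax theorem, with the reweighting used in Lemma~\ref{lem:minimax}, therefore gives a single algorithm with this ratio on all inputs.

For the impossibility bound we use the instance of Gamlath et al.~\cite{GKMSW}. Batch $i$ consists of the edges $a_jb_{i+1-j}$ for $1\le j\le i$, and the adversary may stop after any batch. After batch $i$ the maximum matching has size $i$. Suppose an algorithm with ratio $\rho$ puts total value $m_i$ on batch $i$, in expectation if it is randomized. Then $m_1+\dots+m_i\ge\rho i$ for every $i$.

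Give $a_j$ and $b_j$ the weight $w_j=\max\{k+2-2j,0\}$. The endpoints of an edge of batch $i$ have total weight at least $2(k+1-i)$. The load constraints now give
\[
\rho\,k(k+1)\le2\sum_i(k+1-i)m_i\le2\sum_jw_j\le\frac{(k+1)^2}2,
\]
and so $\rho\le\frac12+\frac1{2k}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{theorem*}[restated]
\mainstatement
\end{theorem*}

\begin{proof}
Run Algorithm~\ref{alg} with a rational parameter $\eps'$ that is a sufficiently small multiple of $\eps/k$. By Lemma~\ref{lem:comm}, every message lists $O_{k,\eps}(n)$ edges. By Lemma~\ref{lem:approx}, the expected size of the output is at least $(1/\gamma_k-\eps/2)\,\E_\nu\mu(G)$ for every rational distribution $\nu$. Lemma~\ref{lem:minimax}, applied with $\eps/2$, turns these protocols into a single randomized protocol and proves the first part.

The second part is Lemma~\ref{lem:lower}.

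For the third part, Lemmas~\ref{lem:gamma3} and~\ref{lem:example} give $\gamma_3=1+1/\sqrt3$, whose reciprocal is $(3-\sqrt3)/2$. For $k\ge4$, Lemma~\ref{lem:gammak} gives $1/\gamma_k\ge(2-\frac1{90k})^{-1}\ge\frac12+\frac1{360k}$.
\end{proof}

\end{document}
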